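\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[round]{natbib}
\setenumerate{label=(\roman*)}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{^{\mathsf T}}
\allowdisplaybreaks

\begin{document}
\title{Identification of differentiated products demand with two consumer groups and one instrument}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nonparametric identification of demand for $J$ differentiated products usually relies on $2J$ instruments, or on $J$ instruments together with $J$ continuous consumer attributes or proxies. This paper shows that, in the linear random coefficients model with unknown taste distributions, the market shares of two consumer groups and one binary price instrument are enough for every $J\geq2$. No completeness condition is used. The required rank condition holds generically, and it holds in mixed logit models in which the groups have different slopes. With three groups and instruments for all prices, I also allow for arbitrary income effects.
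\end{abstract}

\section{Introduction}

This paper studies how much consumer-level data and how many instruments are needed to nonparametrically identify demand for differentiated products. Each of $J$ products has an unobserved quality that varies across markets and is correlated with prices. In applications, $J$ is large, while the analyst has a few coarse demographics and a few cost shifters. Existing nonparametric results do not cover this situation. The leading one, due to \citet{BH24}, needs at least $J$ continuously distributed consumer attributes, and instruments that are complete for all $J$ prices. I show that in the linear random coefficients model neither requirement has to grow with $J$. One \emph{binary} consumer attribute and one \emph{binary} instrument for price suffice.

The argument uses two standard features of the model. First, all consumers in a market face the same unobserved qualities, so the shares of one group are a function of the shares of the other group and of the observed characteristics. Second, utility maximization makes the Jacobian of each group's demand symmetric, both with respect to qualities and with respect to prices. A rival explanation of the data relabels the unobserved qualities, and it has to preserve symmetry for both groups at once. I show that only affine relabelings can do so. Hence, before any instrument is used, demand is known up to one number per characteristic: the location of its random coefficient. A linear instrumental variables regression recovers these numbers.

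I give two identification results. The first uses two groups. It leaves the joint distribution of random slopes and intercepts in each group unspecified, and it allows all market-level variables to be bounded. It requires a rank condition, which I verify for mixed logit demand and show to be generic. Neither the number of groups nor the number of moment conditions can be reduced. The second result uses three groups and lets prices enter utility in an arbitrary way. It keeps the price instruments of \citet{BH24}, but replaces their $J$ continuous attributes by one attribute with three values.

The paper contributes to the literature on identification of the demand models of \citet{B94} and \citet{BLP95}. With market-level data, \citet{BH14} use instruments that are complete for the $J$ shares and the $J$ prices, or for the shares alone if price enters only through the quality index. \citet{DHK22} build on this to recover random coefficients. \citet{BCHL26} identify price counterfactuals from $J$ price instruments and $J$ possibly endogenous proxies. \citet{FP26} identifies average elasticities from at least $J$ instruments and a control function.\footnote{For recent work on estimation, see \citet{M26}, who reduces dimension through invariance restrictions and maintains completeness, and \citet{G26}, who uses micro data and a logit link.} The closest paper is \citet{BH24}. They note that more structure can lower their requirements, and they illustrate this with a semiparametric nested logit model. In parametric models, it has been understood since \citet{BLP04} that micro data leave only a linear regression to be instrumented. I show that this conclusion does not depend on any parametric distributional assumption. My results do not nest those of \citet{BH24}, whose demand system need not come from utility maximization.

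The proofs also draw on other work. Studying the map between the latent variables of two observationally equivalent structures goes back at least to \citet{M08}. \citet{AR19} use symmetry of cross derivatives to identify utility indices of \emph{observed} exogenous regressors. Here, symmetry is used to identify the \emph{unobserved} arguments of demand. One step differentiates a map whose Jacobian has prescribed eigenvectors, a technique from the study of conservation laws \citep{JK10,BJK17}.

Section~\ref{sec:model} sets up the model. Section~\ref{sec:id} contains the main result, conditions for the rank assumption, and identification of the taste distributions. Section~\ref{sec:three} allows for income effects. Section~\ref{sec:nec} shows which requirements cannot be dropped, and Section~\ref{sec:conc} concludes. Proofs are collected in Appendix~\ref{app}.

\section{Demand with Consumer Groups}\label{sec:model}

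In each market, consumers choose among $J\geq2$ inside goods and an outside good whose utility is zero. Every consumer belongs to an observed group $g\in\{1,2\}$ (e.g., low and high income). The utility from good $j\neq0$ is
\[
\xi_j+x_j\tr\beta+\varepsilon_j .
\]
The vector $x_j\in\R^K$, $K\geq1$, collects price and other observed characteristics, and $X$ is the $J\times K$ matrix with rows $x_j\tr$. The unobserved qualities $\xi\in\R^J$ are common to all consumers in the market and may be correlated with $X$. The slopes $\beta\in\R^K$ and the intercepts $\varepsilon\in\R^J$ vary across consumers.\footnote{A positive random coefficient on $\xi_j$ is allowed, since utility can be divided by it. The whole analysis can also be conditioned on further market-level covariates. These may be endogenous and may affect tastes in any way.} Let $\sigma_g(\xi,X)\in\R^J$ be the choice probabilities of the inside goods in group $g$. The market shares are $s_g=\sigma_g(\xi,X)$, and $Z$ denotes the instruments.

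It is convenient to treat $\xi$ as column $0$ of the matrix $(\xi,X)$, so that $x_{j0}=\xi_j$. For $k=0,\dots,K$, I write $D_k$ for the $J\times J$ Jacobian with respect to column $k$, and $\partial^k_v=\sum_jv_j\,\partial/\partial x_{jk}$ for the derivative when column $k$ moves in direction $v\in\R^J$. Let $H_g=D_0\sigma_g$.

\begin{assumption}[Data]\label{a:data}
The joint distribution of $(s_1,s_2,X,Z)$ across markets is known.
\end{assumption}

\begin{assumption}[Exclusion and Smoothness]\label{a:reg}
For each group $g$,
\begin{enumerate}
\item $(\beta,\varepsilon)$ has an unknown distribution $F_g$ that does not depend on $(\xi,X,Z)$;
\item $\sigma_g$ is twice continuously differentiable on $\R^{J\times(K+1)}$, and $H_g$ is everywhere nonsingular.
\end{enumerate}
\end{assumption}

Assumption~\ref{a:reg} allows any dependence between $\beta$ and $\varepsilon$, and it imposes no relation between $F_1$ and $F_2$. Part (ii) holds, for instance, if $\beta$ has finite second moments and $\varepsilon$ contains an independent logit or nondegenerate normal component. The assumption implies that every $D_k\sigma_g$ is symmetric, that $H_g$ is positive definite, and that $\sigma_g(\cdot,X)$ is invertible (Lemma~\ref{l:sym}).

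A \emph{structure} consists of the distributions $F_g$ and a distribution of $(\xi,X,Z)$ satisfying Assumption~\ref{a:reg}. Two structures are \emph{observationally equivalent} if they generate the same distribution of observables. I mark the objects of a rival structure with a tilde. The qualities it assigns to a market are $\tilde\xi=\tilde\sigma_1^{-1}(s_1,X)$. For any $a\in\R^J$, $b>0$, and $\lambda\in\R^K$, the substitution
\begin{equation}\label{e:triv}
\tilde\xi=a+b\xi+X\lambda,\qquad\tilde\beta=b\beta-\lambda,\qquad\tilde\varepsilon=b\varepsilon-a
\end{equation}
multiplies all utilities by $b$, so it gives an observationally equivalent structure. The constants $a$ and $b$ are normalizations. The vector $\lambda$ is not, since it changes price elasticities.

\section{Identification}\label{sec:id}

\subsection{Two Groups}

\begin{assumption}[Support]\label{a:supp}
The support of $(\xi,X)$ is the closure of a connected open set $U\subseteq\R^{J\times(K+1)}$.
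\end{assumption}

The set $U$ can be arbitrarily small, and the variation in it need not be exogenous. For example, prices may vary given $\xi$ because of unobserved cost shocks that are correlated with $\xi$. Characteristics that do not vary across markets are absorbed by $\varepsilon$.

The two groups must also differ. Since $H_1$ and $H_2$ are symmetric and positive definite, the matrix $T=H_1^{-1}H_2$ has real eigenvalues $\theta_1,\dots,\theta_J$ and a basis of eigenvectors $r_1,\dots,r_J$. For $i\neq j$, define $c_{ij}=(c^0_{ij},\dots,c^K_{ij})\in\R^{K+1}$ by
\begin{equation}\label{e:c}
c_{ij}^k=r_i\tr\big(\partial^k_{r_j}H_2-\theta_j\,\partial^k_{r_j}H_1\big)r_j .
\end{equation}
Up to a factor that does not depend on $k$, this is the rate at which $r_j$ turns toward $r_i$ when column $k$ moves along $r_j$.

\begin{definition}\label{d:rank}
The \emph{rank condition} holds at $(\xi,X)$ if $\theta_1,\dots,\theta_J$ are distinct and, for all $i\neq j$, the two vectors $c_{ij}$ and $c_{ji}$ are linearly independent.
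\end{definition}

The definition does not depend on how the eigenvectors are scaled or ordered.

\begin{assumption}[Rank]\label{a:rank}
The rank condition holds on a dense subset of $U$.
\end{assumption}

Assumptions~\ref{a:supp} and~\ref{a:rank} are imposed only on the true structure. Section~\ref{sec:prim} gives primitive conditions for the latter.

\begin{proposition}\label{p:main}
Suppose Assumptions~\ref{a:data}--\ref{a:rank} hold. Then for every observationally equivalent structure there are $a\in\R^J$, $b>0$, and $\lambda\in\R^K$ such that, on the support of $(\xi,X)$,
\[
\tilde\xi=a+b\xi+X\lambda\qquad\text{and}\qquad\tilde\sigma_g(a+b\xi+X\lambda,X)=\sigma_g(\xi,X),\quad g=1,2 .
\]
\end{proposition}

By \eqref{e:triv}, every $(a,b,\lambda)$ can occur, so the proposition describes exactly what can be learned about demand on the support without instruments. In particular, for $k\geq1$,
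\begin{equation}\label{e:jac}
D_k\tilde\sigma_g=D_k\sigma_g-(\lambda_k/b)H_g .
\end{equation}
Thus the own- and cross-price effects of all goods, in both groups and in all markets, are known up to one common scalar.

To see the idea, write $\tilde\xi=\psi(\xi,X)$. Symmetry in both groups forces each matrix $D_k\psi$ to have the eigenvectors $r_1,\dots,r_J$. Let $b_j\in\R^{K+1}$ list the eigenvalues of $D_0\psi,\dots,D_K\psi$ on $r_j$. Mixed partial derivatives of $\psi$ are equal, and this implies that $b_j-b_i$ is parallel both to $c_{ij}$ and to $c_{ji}$. The rank condition then gives $b_i=b_j$. So each $D_k\psi$ is a multiple of the identity, which for $J\geq2$ makes $\psi$ affine.

It remains to determine $\lambda$. The next assumption is imposed on rival structures as well.

\begin{assumption}[Instruments]\label{a:iv}
$Z$ is a $J\times K$ matrix, $(\xi,X,Z)$ has finite second moments, and
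\begin{enumerate}
\item $\E[\xi]=0$ and $\E[Z\tr\xi]=0$;
\item $C=\E[(Z-\E Z)\tr X]$ is nonsingular.
\end{enumerate}
\end{assumption}

These are the conditions for a linear instrumental variables regression with product dummies. Exogenous characteristics serve as their own instruments. If $K=1$, one can take $Z=(z,0,\dots,0)\tr$, where $z$ is a binary variable that is uncorrelated with $\xi_1$ and correlated with the price of good $1$. No exogenous variation in the other $J-1$ prices is needed.

\begin{corollary}\label{c:iv}
If Assumptions~\ref{a:data}--\ref{a:iv} hold, then $\xi$ is identified up to a positive constant factor. In every market, the matrices $D_k\sigma_g(\xi,X)$, $k\geq1$, are identified. So are the counterfactual shares $\sigma_g(\xi,X^*)$ for all $X^*$ such that $(\xi,X^*)$ is in the support.
\end{corollary}

\subsection{The Rank Condition}\label{sec:prim}

I say that the groups have \emph{mixed logit} demand if, in each group, $\varepsilon_j=\eta_j+e_j-e_0$, where $e_0,\dots,e_J$ are independent standard Gumbel variables that are independent of $(\beta,\eta)$, and the moment generating function of $(\beta,\eta)$ is finite everywhere. The joint distribution of $(\beta,\eta)$ is otherwise arbitrary and group specific. Let $\E_g$ denote the expectation in group $g$, and put
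\[
f_j(x)=\frac{\E_2[\exp(x\tr\beta+\eta_j)]}{\E_1[\exp(x\tr\beta+\eta_j)]},\qquad x\in\R^K .
\]

\begin{proposition}\label{p:logit}
If the groups have mixed logit demand and none of $f_1,\dots,f_J$ is constant, then the rank condition holds at Lebesgue almost every $(\xi,X)$. Hence Assumption~\ref{a:rank} holds for every $U$.
\end{proposition}

The ratio of the moment generating functions of two different distributions is not constant. So the hypothesis holds in the following two leading cases.
\begin{enumerate}
\item Within each group $\beta$ is independent of $\eta$, and the distribution of $\beta$ is not the same in the two groups. Plain logit with two different price coefficients is an example.
\item As in \citet{BLP04}, $(\beta,\eta)=(\pi,\gamma)d+\nu$, where $d$ is a bounded demographic variable, $\nu$ is normal and independent of $d$, and $\pi\neq0$. The groups are the consumers with $d$ below and above a threshold.
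\end{enumerate}
The analyst is not assumed to know that demand is mixed logit. Rival structures still range over everything that Assumption~\ref{a:reg} allows.

Outside the mixed logit class, the rank condition is generic in the following sense.

\begin{corollary}\label{c:gen}
Let $(F_1,F_2)$ satisfy Assumption~\ref{a:reg}, and let $(F_1^*,F_2^*)$ satisfy the hypotheses of Proposition~\ref{p:logit}. Then for all but countably many $t\in[0,1]$, the distributions $(1-t)F_g+tF_g^*$, $g=1,2$, satisfy Assumptions~\ref{a:reg} and~\ref{a:rank}.
\end{corollary}

\subsection{Distribution of Tastes}

Once recovered, $\xi$ is an additive utility shifter that is independent of tastes. It can therefore serve as a special covariate. \citet{K23} uses a latent taste shock in this role in a model with exogenous covariates. The last step of the proof below is the analytic continuation argument of \citet{Ma18} and \citet{F21}.

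\begin{corollary}\label{c:F}
Suppose Assumptions~\ref{a:data}--\ref{a:iv} hold, and restrict attention to structures in which the moment generating function of $\beta$ is finite near zero in each group. Suppose also that either
\begin{enumerate}
\item $U$ contains $\R^J\times\mathcal X$ for some nonempty open set $\mathcal X$; or
\item attention is restricted to structures in which each $\sigma_g(\cdot,X)$ is real analytic.
\end{enumerate}
Then $F_1$ and $F_2$ are identified up to a common scale of utility.
\end{corollary}

Case (ii) allows $U$ to be bounded. It applies when $\varepsilon$ has an independent logit or nondegenerate normal component, even if the parameters of that component are unknown.

\section{Three Groups and Income Effects}\label{sec:three}

With income effects, the Jacobian of demand with respect to prices need not be symmetric. A third group makes it possible to rely only on symmetry with respect to $\xi$. In this section $g\in\{1,2,3\}$ and utility is $\xi_j+\mu_j$. The distribution of $\mu\in\R^J$ depends in an unrestricted way on the group and on the price vector $p$. Given $p$, it does not depend on $\xi$ or on the instruments $z$. The analyst knows the distribution of $(s_1,s_2,s_3,p,z)$, where $s_g=\sigma_g(\xi,p)$.

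\begin{definition}\label{d:irr}
The matrices $H_1,H_2,H_3$ are \emph{irreducible} if the only $J\times J$ matrices $M$ for which $H_1M$, $H_2M$, and $H_3M$ are all symmetric are the multiples of the identity.
\end{definition}

The first of the next two assumptions defines the model. The second concerns only the true structure.

\begin{assumption}[General Price Effects]\label{a:gen}
\mbox{}
\begin{enumerate}
\item Each $\sigma_g$ is continuous, and twice continuously differentiable in $\xi$ with $H_g$ nonsingular;
\item $\sigma_2(\xi,p)=\sigma_1(\xi+\gamma,p)$ for all $(\xi,p)$ and some unknown $\gamma\neq0$;
\item $\xi$ is integrable and $\E[\xi\mid z]=0$.
\end{enumerate}
\end{assumption}

\begin{assumption}[Variation]\label{a:var}
\mbox{}
\begin{enumerate}
\item For almost every $p$, the support of $\xi$ given $p$ is the closure of a connected open set $U_p$, and $H_1,H_2,H_3$ are irreducible on a dense subset of $U_p$;
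\item for almost every $p$, $U_p$ contains two points that differ by $\gamma$;
\item if $h(p)$ is integrable and $\E[h(p)\mid z]=0$, then $h(p)=0$ almost surely.
\end{enumerate}
\end{assumption}

Assumption~\ref{a:gen}(ii) is the index restriction of \citet{BH24}, imposed on only two of the groups. Together with Assumption~\ref{a:var}(ii), it fixes the scale of utility across prices. It replaces their requirement that a common vector of choice probabilities be attained in every market. Assumption~\ref{a:var}(iii) is the completeness condition of \citet{NP03}.

\begin{proposition}\label{p:three}
\mbox{}
\begin{enumerate}
\item Under Assumptions~\ref{a:gen} and~\ref{a:var}, $\xi$ is identified up to a positive constant factor. Once this factor is normalized, each $\sigma_g(\cdot,p)$ is identified on $U_p$ for almost every $p$.
\item In the model of Section~\ref{sec:model} with three groups, Proposition~\ref{p:main} and Corollary~\ref{c:iv} remain true if Assumption~\ref{a:rank} is replaced by irreducibility on a dense subset of $U$.
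\end{enumerate}
\end{proposition}

Irreducibility holds even if the groups differ only in their mean tastes for the products.

\begin{proposition}\label{p:irr}
Fix $p$. Suppose that in group $g$, $\mu_j=\gamma_jd_g+\nu_j+e_j-e_0$, where $d_1,d_2,d_3$ are distinct, $\gamma_1,\dots,\gamma_J$ are distinct and nonzero, and $e_0,\dots,e_J$ are independent standard Gumbel variables. Suppose that $\nu$ is independent of $e$, has the same distribution in all groups, and satisfies $\E[\exp(2\nu_j)]<\infty$ for all $j$. Then $H_1,H_2,H_3$ are irreducible at almost every $\xi$.
\end{proposition}

The distribution of $\nu$ may depend on $p$ in any way.

\section{Necessity}\label{sec:nec}

The next result shows that the numbers of groups and of moment conditions in Corollary~\ref{c:iv} are minimal. It also shows that it is not enough for two groups merely to be different.

\begin{proposition}\label{p:nec}
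Consider the model of Section~\ref{sec:model} under Assumptions~\ref{a:reg}, \ref{a:supp}, and~\ref{a:iv}, with $U$ bounded.
\begin{enumerate}
\item If only group $1$ is observed, then every taste distribution satisfying Assumption~\ref{a:reg} is, after a location shift, consistent with the data and with Assumption~\ref{a:iv}.
\item If one of the $K$ conditions $\E[Z\tr\xi]=0$ is dropped, then $(D_1\sigma_g,\dots,D_K\sigma_g)$ is not identified, whatever the number of groups.
\item Suppose $\beta$ is the same constant in both groups, $\varepsilon_j=e_j-e_0$ in group $1$, and $\varepsilon_j=\gamma_j+e_j-e_0$ in group $2$, where $e_0,\dots,e_J$ are independent standard Gumbel variables and $\gamma_1,\dots,\gamma_J$ are distinct and nonzero. Then the conclusion of Proposition~\ref{p:main} fails for every $J\geq2$.
\end{enumerate}
\end{proposition}

By Propositions~\ref{p:three}(ii) and~\ref{p:irr}, a third group with intercepts $2\gamma$ restores identification in case (iii).

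\section{Conclusion}\label{sec:conc}

Two groups of utility maximizers who face the same unobserved qualities reveal those qualities up to an affine transformation. As a result, nonparametric identification of linear random coefficients demand needs no more instruments than the logit model, however many products there are. With unrestricted income effects, three groups can take the place of $J$ continuous consumer attributes. These results concern population shares. How precisely the model can be estimated from finite samples of consumers and markets is left open.

\appendix
\section{Proofs}\label{app}

I begin with two lemmas, in both of which $K=0$ is allowed. The first collects versions of known facts \citep{Mc81,B94}. I include its proof because no moment or support conditions are imposed on tastes. Let $w(u)=\max\{0,u_1,\dots,u_J\}$ and $\Delta=\{s\in\R^J: s_j>0\text{ for all }j,\ \sum_js_j<1\}$.

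\begin{lemma}\label{l:sym}
Under Assumption~\ref{a:reg}, $D_k\sigma_g$ is symmetric for $k=0,\dots,K$, and $H_g$ is positive definite. The map $\sigma_g(\cdot,X)$ is a bijection from $\R^J$ onto $\Delta$, and its inverse is $C^2$ jointly in $(s,X)$.
\end{lemma}

\begin{proof}
Fix $(\beta,\varepsilon)$ and put $\beta_0=1$. The function $V(\xi,X)=w(\xi+X\beta+\varepsilon)$ is Lipschitz. For almost every $(\xi,X)$, the indicator $y_j$ of choosing good $j$ equals $\partial V/\partial\xi_j$, and $\partial V/\partial x_{ik}=\beta_k\,\partial V/\partial\xi_i$. Hence, in the sense of distributions,
\[
\frac{\partial y_j}{\partial x_{ik}}=\beta_k\frac{\partial^2V}{\partial\xi_i\partial\xi_j}=\frac{\partial y_i}{\partial x_{jk}} .
\]
The indicators are bounded. By Fubini's theorem, the equality of the two outer terms survives integration against $F_g$. This proves symmetry. By revealed preference, the vector $y$ is a monotone map of $\xi$, and so is $\sigma_g$. Thus $H_g$ is positive semidefinite and, being nonsingular, positive definite. It follows that $\sigma_g(\cdot,X)$ is injective. Its range is open, so it lies in $\Delta$.

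Now take $s\in\Delta$, put $\mu=X\beta+\varepsilon$, and let $|\cdot|$ be the maximum norm. Optimality of the choice gives $\xi\tr y\geq w(\xi)-2\min\{|\mu|,|\xi|\}$. By dominated convergence, $\xi\tr\sigma_g(\xi,X)\geq w(\xi)-o(|\xi|)$ as $|\xi|\to\infty$. Also, $w(\xi)-\xi\tr s\geq\kappa|\xi|$, where $\kappa=\min\{s_1,\dots,s_J,1-\sum_js_j\}>0$. So $\xi\tr(\sigma_g(\xi,X)-s)>0$ on the boundary of a large ball. By symmetry of $H_g$, the map $\sigma_g(\cdot,X)-s$ is a gradient. Its potential attains its minimum over the ball at an interior point, where $\sigma_g=s$. Smoothness of the inverse follows from the inverse function theorem applied to $(\xi,X)\mapsto(\sigma_g(\xi,X),X)$.
\end{proof}

\begin{lemma}\label{l:aff}
Let $J\geq2$, let $U\subseteq\R^{J\times(K+1)}$ be open and connected, and let $\psi:U\to\R^J$ be $C^1$. If each of $D_0\psi,\dots,D_K\psi$ is a multiple of the identity at every point of a dense subset of $U$, then $\psi(\xi,X)=a+b\xi+X\lambda$ for some constants $a\in\R^J$, $b\in\R$, and $\lambda\in\R^K$.
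\end{lemma}

\begin{proof}
By continuity, $D_k\psi=h_kI$ on all of $U$ for some scalar functions $h_k$. On any open box in $U$, $\psi_j$ therefore depends only on row $j$ of $(\xi,X)$. So $h_k=\partial\psi_1/\partial x_{1k}$ depends only on row $1$, while $h_k=\partial\psi_2/\partial x_{2k}$ depends only on row $2$. Hence $h_k$ is locally constant, and thus constant on $U$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:main}}\label{app:main}

\noindent\emph{Step 1.} Take an observationally equivalent structure and define
\[
\psi(\xi,X)=\tilde\sigma_1^{-1}(\sigma_1(\xi,X),X).
\]
By Lemma~\ref{l:sym}, $\psi$ is well defined and $C^2$. The event $s_2=\tilde\sigma_2(\tilde\sigma_1^{-1}(s_1,X),X)$ involves only observables. It has probability one under the rival structure, and hence under the true one. By continuity,
\begin{equation}\label{e:eq}
\sigma_g(\xi,X)=\tilde\sigma_g(\psi(\xi,X),X)\quad\text{on the closure of }U,\text{ for each }g .
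\end{equation}
Let $B_k=D_k\psi$, and evaluate objects with a tilde at $(\psi(\xi,X),X)$. Differentiating \eqref{e:eq} on $U$ gives
\[
H_g=\tilde H_gB_0,\qquad D_k\sigma_g=\tilde H_gB_k+D_k\tilde\sigma_g\quad(k\geq1).
\]
Thus $B_0$ is invertible and, by Lemma~\ref{l:sym},
\begin{equation}\label{e:symB}
\tilde H_gB_k\text{ is symmetric for each }g\text{ and each }k=0,\dots,K .
\end{equation}

\noindent\emph{Step 2.} Let $\tilde T=\tilde H_1^{-1}\tilde H_2$. By \eqref{e:symB},
\[
\tilde H_1B_k\tilde T=B_k\tr\tilde H_1\tilde T=B_k\tr\tilde H_2=\tilde H_2B_k=\tilde H_1\tilde TB_k .
\]
So every $B_k$ commutes with $\tilde T$. In particular, $T=B_0^{-1}\tilde TB_0=\tilde T$. Therefore
\begin{equation}\label{e:comm}
B_kT=TB_k\quad\text{on }U,\qquad k=0,\dots,K .
\end{equation}

\noindent\emph{Step 3.} Fix a point of $U$ at which the rank condition holds. From now on $\theta_j$ and $r_j$ denote the values at this point and are treated as constants. Since the $\theta_j$ are distinct, \eqref{e:comm} gives $B_kr_j=b_{jk}r_j$ at this point for some numbers $b_{jk}$. The row vectors $\ell_i=r_i\tr H_1$ satisfy $\ell_iT=\theta_i\ell_i$. Hence $\ell_ir_j=0$ for $j\neq i$, and so $\ell_iB_k=b_{ik}\ell_i$.

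Let $\partial$ be any directional derivative. Differentiating \eqref{e:comm} yields
\[
(\partial B_k)T-T(\partial B_k)=(\partial T)B_k-B_k(\partial T).
\]
Multiply by $\ell_i$ on the left and by $r_j$ on the right, and use $\partial T=H_1^{-1}(\partial H_2-(\partial H_1)T)$. This gives
\[
(\theta_j-\theta_i)\,\ell_i(\partial B_k)r_j=(b_{jk}-b_{ik})\,r_i\tr(\partial H_2-\theta_j\partial H_1)r_j .
\]
Take $\partial=\partial^l_{r_j}$, where $l\in\{0,\dots,K\}$. Then $(\partial B_k)r_j=\partial^l_{r_j}\partial^k_{r_j}\psi$, which is symmetric in $(k,l)$ because $\psi$ is $C^2$. By \eqref{e:c}, for $i\neq j$,
\[
(b_{jk}-b_{ik})\,c^l_{ij}=(b_{jl}-b_{il})\,c^k_{ij}\qquad\text{for all }k,l\in\{0,\dots,K\}.
\]
Let $b_j=(b_{j0},\dots,b_{jK})$. If $b_j\neq b_i$, the last display says that $c_{ij}$ is a multiple of $b_j-b_i$. Exchanging $i$ and $j$ shows that $c_{ji}$ is one as well. This contradicts the rank condition. So $b_1=\dots=b_J$, and every $B_k$ is a multiple of the identity at the chosen point.

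\medskip\noindent\emph{Step 4.} By Assumption~\ref{a:rank} and Lemma~\ref{l:aff}, $\psi=a+b\xi+X\lambda$ on $U$, and by continuity on its closure. Since $H_1=b\tilde H_1$, it follows that $b>0$. Together with \eqref{e:eq}, this is the claim.\qed

\subsection{Proof of Corollaries~\ref{c:iv} and~\ref{c:F}}

The vector $\tilde\xi$ is a function of observables, so its moment conditions hold under the true distribution. By Proposition~\ref{p:main},
\[
0=\E[(Z-\E Z)\tr\tilde\xi]=b\,\E[(Z-\E Z)\tr\xi]+C\lambda=C\lambda .
\]
Hence $\lambda=0$, and $\E[\tilde\xi]=0$ gives $a=0$. Thus $\tilde\xi=b\xi$, and $\tilde\sigma_g(b\xi,X^*)=\sigma_g(\xi,X^*)$ whenever $(\xi,X^*)$ is in the support. The derivatives with respect to characteristics agree on $U$ and, by continuity, on its closure. This proves Corollary~\ref{c:iv}.

For Corollary~\ref{c:F}, rescale the rival structure so that $b=1$. There is a nonempty open set $\mathcal X$ such that $\tilde\sigma_g=\sigma_g$ on $\R^J\times\mathcal X$. This is immediate in case (i). In case (ii), it follows by analytic continuation in $\xi$ from a box contained in $U$. For fixed $X$ and almost every $\xi$, the share of the outside good is $\Pr(X\beta+\varepsilon\leq-\xi)$. So $X\beta+\varepsilon$ has the same distribution under $F_g$ and $\tilde F_g$ for all $X\in\mathcal X$. Their characteristic functions therefore satisfy $\varphi_g(X\tr t,t)=\tilde\varphi_g(X\tr t,t)$ for all $t\in\R^J$ and $X\in\mathcal X$. For $t\neq0$, the set $\{X\tr t:X\in\mathcal X\}$ is open in $\R^K$. The moment condition on $\beta$ makes $\varphi_g(\cdot,t)$ and $\tilde\varphi_g(\cdot,t)$ real analytic on $\R^K$, so they coincide. The case $t=0$ follows by continuity.\qed

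\subsection{Proof of Proposition~\ref{p:logit} and Corollary~\ref{c:gen}}

The rank condition is a property of the finite array $\mathcal A$ that consists of $H_1$, $H_2$, and their first derivatives at a point. The next lemma allows me to verify it far from the support of the data.

\begin{lemma}\label{l:poly}
If the rank condition holds for an array $\mathcal A^*$, then there is a rational function $P$ of the array, whose denominator is a power of $\det H_1$, such that $P(\mathcal A^*)\neq0$ and the rank condition holds whenever $P(\mathcal A)\neq0$.
\end{lemma}

\begin{proof}
Let $v$ be the sum of the $J$ eigenvectors at $\mathcal A^*$. For a general array, put $r_j=\prod_{l\neq j}(T-\theta_lI)v$. By the Cayley--Hamilton theorem, $Tr_j=\theta_jr_j$. Define $c_{ij}$ by \eqref{e:c} with these vectors, and let
\[
P=\prod_{i\neq j}(\theta_i-\theta_j)\big(\|c_{ij}\|^2\|c_{ji}\|^2-(c_{ij}\tr c_{ji})^2\big).
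\]
This is a polynomial in $\theta_1,\dots,\theta_J$, the entries of $T$, and the derivatives of $H_1$ and $H_2$. It is symmetric in $\theta_1,\dots,\theta_J$. So these can be eliminated in favor of the coefficients of the characteristic polynomial of $T$, and $P$ has the stated form. At $\mathcal A^*$ every $r_j$ is nonzero, so $P(\mathcal A^*)\neq0$. Conversely, if $P\neq0$, then the eigenvalues are distinct, every $r_j$ is nonzero, and $c_{ij}$ and $c_{ji}$ are linearly independent.
\end{proof}

\begin{lemma}\label{l:fe}
Let $f,g,h:\R\to\R$ be real analytic, with $f$ and $g$ positive and nonconstant. Writing $f=f(x)$, $g=g(y)$, and $h=h(x+y)$, the equation
\begin{equation}\label{e:fe}
(h-g)^2f'+(h-f)^2g'=(f-g)^2h'
\end{equation}
cannot hold for all $(x,y)\in\R^2$.
\end{lemma}

\begin{proof}
Suppose it does. None of $f-g$, $h-f$, $h-g$, $f'$, $g'$ vanishes identically on $\R^2$. Choose an open rectangle $I_1\times I_2$ on which none of them vanishes. On it, let
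\[
N_1=\frac{(f-g)(h-g)}{h-f},\qquad N_2=\frac{(g-f)(h-f)}{h-g}.
\]
Since $1/N_1=1/(f-g)-1/(h-g)$, equation \eqref{e:fe} says that $\partial_x(1/N_1)=g'/N_1^2$, that is, $\partial_xN_1=-g'(y)$. Symmetrically, $\partial_yN_2=-f'(x)$. So $N_1=-g'(y)(x-\alpha(y))$ and $N_2=\phi(x)-f'(x)y$ for some analytic functions $\alpha$ on $I_2$ and $\phi$ on $I_1$. Because $N_1N_2=-(f-g)^2$,
\begin{equation}\label{e:sq}
(f(x)-g(y))^2=g'(y)\,(x-\alpha(y))\,(\phi(x)-f'(x)y).
\end{equation}
As $y$ varies, the left side spans the three-dimensional space generated by $1,f,f^2$. If $\alpha$ were constant, the right side would span at most two dimensions. So $\alpha$ is not constant.

For each $y\in I_2$, solving \eqref{e:sq} for $\phi$ extends $\phi$ to $\R$ as a real analytic function divided by $x-\alpha(y)$. Any two of these extensions agree, as one sees by clearing denominators. Since $\alpha$ takes two different values, the extension has no pole. Thus $\phi$ is real analytic on $\R$, and \eqref{e:sq} holds on $\R\times I_2$.

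Setting $x=\alpha(y)$ in \eqref{e:sq} gives $f(\alpha(y))=g(y)$. Hence $f'(\alpha(y))\alpha'(y)=g'(y)\neq0$. Differentiating \eqref{e:sq} in $x$ at $x=\alpha(y)$ gives $\phi(\alpha(y))=f'(\alpha(y))y$. Substituting $x=\alpha(t)$, $t\in I_2$, into \eqref{e:sq} now yields
\[
\alpha'(t)\,(g(t)-g(y))^2=g'(t)g'(y)\,(\alpha(t)-\alpha(y))(t-y).
\]
The right side is symmetric in $(t,y)$, and $g$ is injective on $I_2$. So $\alpha'$ is a nonzero constant, and
\[
(g(t)-g(y))^2=g'(t)g'(y)(t-y)^2 .
\]
Fix $y\in I_2$. The last equation says that $g'(y)/(g(t)-g(y))-1/(t-y)$ has zero derivative in $t$. Let $c$ be its value for $t>y$ in $I_2$. Then
\[
(g(t)-g(y))\,(1+c(t-y))=g'(y)(t-y),
\]
first for those $t$ and then, by analyticity, for all real $t$. If $c\neq0$, this fails at $t=y-1/c$. If $c=0$, then $g$ is affine and nonconstant, so it is not positive on $\R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:logit}]
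\emph{Step 1.} Let $\Lambda(u)=\log(1+\sum_j\exp u_j)$ and $\bar\beta=(\beta_0,\dots,\beta_K)$, where $\beta_0=1$. Subscripts on $\Lambda$ denote partial derivatives, evaluated at $u=\xi+X\beta+\eta$. Then
\[
(H_g)_{ll'}=\E_g[\Lambda_{ll'}],\qquad\partial(H_g)_{ll'}/\partial x_{nk}=\E_g[\beta_k\Lambda_{ll'n}].
\]
All derivatives of $\Lambda$ are polynomials in the logit probabilities $q_j=\Lambda_j$. These are holomorphic and bounded by $\sqrt2$ on the set where $|\operatorname{Im}u_l|<\pi/4$ for all $l$. So, for each $X$, the array $\mathcal A$ is real analytic in $\xi\in\R^J$. A nonzero real analytic function vanishes only on a null set, and the set of $(\xi,X)$ where the rank condition holds is open. By Lemma~\ref{l:poly} and Fubini's theorem, it thus suffices to show that for almost every $X$ the rank condition holds at \emph{some} $\xi$.

\medskip\noindent\emph{Step 2.} For $i\neq j$, let
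\[
f_{ij}(x)=\frac{\E_2[\exp(x\tr\beta+\eta_i+\eta_j)]}{\E_1[\exp(x\tr\beta+\eta_i+\eta_j)]}.
\]
From here on $f_i$, $f_j$, and $f_{ij}$, as well as their gradients, are evaluated at $x_i$, $x_j$, and $x_i+x_j$, respectively. Define
\[
Q_{ij}=(f_{ij}-f_j)^2\nabla f_i+(f_{ij}-f_i)^2\nabla f_j-(f_i-f_j)^2\nabla f_{ij}\in\R^K .
\]
This function of $(x_i,x_j)$ is real analytic. To see that it is not identically zero, pick points at which $\nabla f_i\neq0$ and $\nabla f_j\neq0$, and a direction $v$ that is orthogonal to neither gradient. Restrict $x_i$ and $x_j$ to the lines through these points in direction $v$. The identity $v\tr Q_{ij}=0$ would then contradict Lemma~\ref{l:fe}. The function $f_i-f_j$ is also analytic and not identically zero. Hence, for almost every $X$,
\begin{equation}\label{e:goodX}
f_i\neq f_j\quad\text{and}\quad Q_{ij}\neq0\qquad\text{for all }i\neq j .
\end{equation}

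\noindent\emph{Step 3.} Fix $X$ satisfying \eqref{e:goodX}. Set $\xi_1=\dots=\xi_J=\log\tau$ and let $\tau\downarrow0$. With $m_j=\exp(x_j\tr\beta+\eta_j)$, the logit probabilities satisfy $|q_j-\tau m_j|\leq\tau^2m_j\sum_lm_l$. Therefore, for distinct indices $i,j,n$,
\begin{align*}
\Lambda_{jj}&=\tau m_j+O(\tau^2),&\Lambda_{ij}&=-\tau^2m_im_j+O(\tau^3),\\
\Lambda_{jjj}&=\tau m_j+O(\tau^2),&\Lambda_{ijj}&=-\tau^2m_im_j+O(\tau^3),&\Lambda_{ijn}&=O(\tau^3).
\end{align*}
The constants in the remainders are polynomials in $m_1,\dots,m_J$. So the expansions can be multiplied by $\beta_k$ and integrated.

It follows that $T=\operatorname{diag}(f_1,\dots,f_J)+O(\tau)$. For small $\tau$ the eigenvalues are thus distinct, with $\theta_j=f_j+O(\tau)$. The eigenvector $r_j$ can be scaled so that its $j$th coordinate is $1$ and its other coordinates are $O(\tau)$.

Fix $i\neq j$ and abbreviate $\omega=\E_1[m_im_j]$, $A=f_{ij}-f_i$, and $B=f_{ij}-f_j$. Note that $A-B=f_j-f_i\neq0$. Row $j$ of the equation $(H_2-\theta_iH_1)r_i=0$ reads
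\[
\tau\,\E_1[m_j](A-B)(r_i)_j-\tau^2\omega A=O(\tau^3).
\]
Hence $(r_i)_j/\tau\to\rho$, where $\rho\,\E_1[m_j]=\omega A/(A-B)$.

\medskip\noindent\emph{Step 4.} By \eqref{e:c},
\[
c_{ij}=\sum_{l,l',n}(r_i)_l(r_j)_{l'}(r_j)_n\,(\E_2-\theta_j\E_1)[\bar\beta\Lambda_{ll'n}].
\]
All terms are $O(\tau^3)$ except those with $(l,l',n)=(i,j,j)$ or $(j,j,j)$. So
\[
c_{ij}/\tau^2\to-(\E_2-f_j\E_1)[\bar\beta m_im_j]+\rho\,(\E_2-f_j\E_1)[\bar\beta m_j].
\]
The identities $\E_2[m_j]=f_j\E_1[m_j]$ and $\E_2[m_im_j]=f_{ij}\E_1[m_im_j]$, together with their derivatives in $x_j$, give
\begin{align*}
(\E_2-f_j\E_1)[\bar\beta m_j]&=\E_1[m_j]\,(0,\nabla f_j),\\
(\E_2-f_j\E_1)[\bar\beta m_im_j]&=\omega\,\big(B\zeta+(0,\nabla f_{ij})\big).
\end{align*}
Here $\zeta=\E_1[\bar\beta m_im_j]/\omega$ is symmetric in $(i,j)$ and has $\zeta_0=1$. Substituting, and then exchanging $i$ and $j$, I obtain
\[
-\frac{c_{ij}}{\omega\tau^2}\to B\zeta+\Big(0,\ \nabla f_{ij}-\frac{A\nabla f_j}{A-B}\Big),\qquad
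-\frac{c_{ji}}{\omega\tau^2}\to A\zeta+\Big(0,\ \nabla f_{ij}+\frac{B\nabla f_i}{A-B}\Big).
\]
The $2\times2$ minor formed by coordinates $0$ and $k$ of these two limits is the $k$th coordinate of
\[
(B-A)\nabla f_{ij}+\frac{B^2\nabla f_i+A^2\nabla f_j}{A-B}=\frac{Q_{ij}}{A-B}.
\]
By \eqref{e:goodX}, it is nonzero for some $k$. Hence the rank condition holds for all sufficiently small $\tau$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:gen}]
Demand is linear in the taste distribution, and convex combinations of positive definite matrices are positive definite. So Assumption~\ref{a:reg} holds for all $t$, and at each point the array $\mathcal A$ is affine in $t$. Choose a countable dense set of points at which $(F_1^*,F_2^*)$ satisfies the rank condition. At each of them, Lemma~\ref{l:poly} provides a rational function of $t$ that is nonzero at $t=1$. The rank condition can fail there only at its finitely many zeros. Discard these countably many values of $t$.
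\end{proof}

\subsection{Proof of Propositions~\ref{p:three} and~\ref{p:irr}}

\begin{proof}[Proof of Proposition~\ref{p:three}]
I start with (ii). Step 1 of Appendix~\ref{app:main} applies to all three groups. It shows that $H_gB_0^{-1}=\tilde H_g$ and $H_gB_0^{-1}B_k=\tilde H_gB_k$ are symmetric for all $g$ and $k$. At a point of irreducibility, $B_0^{-1}$ and $B_0^{-1}B_k$ are therefore multiples of the identity, and so is every $B_k$. Lemma~\ref{l:aff} applies, and the rest of the argument is unchanged.

For (i), condition on $p$ and apply the same argument with $K=0$. For almost every $p$, it gives $a(p)\in\R^J$ and $b(p)>0$ such that $\tilde\xi=a(p)+b(p)\xi$ and $\tilde\sigma_g(a(p)+b(p)\xi,p)=\sigma_g(\xi,p)$ on the closure of $U_p$. Take $\xi\in U_p$ with $\xi+\gamma\in U_p$. By Assumption~\ref{a:gen}(ii), applied to both structures,
\[
\tilde\sigma_1(a(p)+b(p)\xi+\tilde\gamma,p)=\sigma_2(\xi,p)=\sigma_1(\xi+\gamma,p)=\tilde\sigma_1(a(p)+b(p)\xi+b(p)\gamma,p).
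\]
Injectivity gives $\tilde\gamma=b(p)\gamma$. Since $\gamma\neq0$, $b(p)$ equals a constant $b$. Then $a(p)=\tilde\xi-b\xi$ is integrable and $\E[a(p)\mid z]=0$. By completeness, $a(p)=0$ almost surely.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:irr}]
Irreducibility means that the linear system $(H_gM)_{ij}=(H_gM)_{ji}$, for $i<j$ and $g=1,2,3$, has rank $J^2-1$. This is the largest possible rank, since $M=I$ is always a solution. The coefficients are real analytic in $\xi$, as in the proof of Proposition~\ref{p:logit}. So it suffices to find one $\xi$ at which a minor of order $J^2-1$ is nonzero.

Set $\xi_j=\log\tau$ for all $j$, and let $m_j=\exp(\gamma_jd_g+\nu_j)$ in group $g$. By dominated convergence, as $\tau\downarrow0$, $(H_g)_{jj}/\tau\to\E_g[m_j]$ and $(H_g)_{ij}/\tau^2\to-\E_g[m_im_j]$ for $i\neq j$. Divide each equation by $\tau$, and replace the unknowns $M_{jj}$ by $n_j=\tau M_{jj}$. This does not change the rank. The coefficients converge to those of the system
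\[
\E_g[m_i]M_{ij}-\E_g[m_j]M_{ji}+\E_g[m_im_j](n_i-n_j)=0,\qquad i<j,\quad g=1,2,3 .
\]
As a function of $d_g$, the left side is a linear combination of three exponentials with the distinct exponents $\gamma_i$, $\gamma_j$, and $\gamma_i+\gamma_j$. By Rolle's theorem, a nontrivial such combination has at most two real zeros. Hence $M_{ij}=M_{ji}=0$ and $n_i=n_j$. The limit system thus has rank $J^2-1$, and so does the original system for small $\tau$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:nec}}

\noindent\emph{Part (i).} Let $\sigma$ be the demand generated by the given taste distribution, and put $\delta=\sigma^{-1}(s_1,X)$. By Lemma~\ref{l:sym}, $\delta$ is a continuous function of $(\xi,X)$, so it is bounded. Let $\lambda=-C^{-1}\E[(Z-\E Z)\tr\delta]$ and $a=-\E[\delta+X\lambda]$. The qualities $\tilde\xi=a+\delta+X\lambda$ satisfy Assumption~\ref{a:iv}. With the tastes $(\beta-\lambda,\varepsilon-a)$, they generate $s_1$.

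\medskip\noindent\emph{Part (ii).} Take $\lambda\neq0$ orthogonal to the $K-1$ remaining rows of $C$. Apply \eqref{e:triv} with $b=1$ and $a=-\E[X]\lambda$. All remaining moment conditions hold, while \eqref{e:jac} shows that some $D_k\sigma_g$ changes.

\medskip\noindent\emph{Part (iii).} I first construct a nonaffine relabeling and then show that it comes from a random utility model. The map from $s_1$ to $s_2$ has the form of a Langmuir isotherm, and the function $t$ below is one of its Riemann invariants \citep{RAA70}.

Let $\delta=\xi+X\beta$, and put $\delta_0=\gamma_0=0$, $y_j=\exp\delta_j$, and $\rho_j=\exp\gamma_j$. Including the outside good, the shares $\sigma_{1j}(\delta)$ are proportional to $y_j$, and the shares $\sigma_{2j}(\delta)$ are proportional to $\rho_jy_j$. Between two adjacent values of $\rho_0,\dots,\rho_J$, the function $t\mapsto\sum_{j=0}^J\rho_jy_j/(\rho_j-t)$ increases from $-\infty$ to $\infty$ with positive derivative. Fix one such interval, and let $t(\delta)>0$ be the root in it. By the implicit function theorem, $t$ is smooth and $\nabla t\neq0$. By construction,
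\[
\sum_{j=0}^J\frac{\sigma_{2j}}{\rho_j-t}=0,\qquad\sum_{j=0}^J\frac{\sigma_{1j}}{\rho_j-t}=\frac1t\sum_{j=0}^J\sigma_{1j}\Big(\frac{\rho_j}{\rho_j-t}-1\Big)=-\frac1t .
\]
Define $v_j(\delta)=\log|\rho_j-t|-\log|1-t|$, so that $v_0=0$. Then
\[
\sum_{j=1}^J\sigma_{2j}\,dv_j=\frac{dt}{1-t},\qquad\sum_{j=1}^J\sigma_{1j}\,dv_j=\frac{dt}{t}+\frac{dt}{1-t}.
\]
So $\sum_j\sigma_{gj}\,dv_j=d\omega_g$ for a smooth function $\omega_g$ of $\delta$.

Let $W_g$ be the logit surplus function, with $\nabla W_g=\sigma_g$, and let $\Psi_c(\delta)=\delta+cv(\delta)$. Take concentric open balls $O_1\subset O_2\subset O_3\subset O_4$ of strictly increasing radii, with $O_1$ containing the support of $\delta$. For small $c$, $\Psi_c$ is a diffeomorphism from $O_4$ onto a set containing the closure of $O_3$, and it maps $O_1$ into $O_2$. Since $d(W_g+c\omega_g)=\sigma_g\tr d\Psi_c$, the function $W_g^c=(W_g+c\omega_g)\circ\Psi_c^{-1}$ has gradient $\sigma_g\circ\Psi_c^{-1}$ on $O_3$. Let $\chi_g$ be the product of $W_g^c-W_g$ with a fixed smooth cutoff that equals one on $O_2$ and has compact support in $O_3$. Define $\tilde\sigma_g=\sigma_g+\nabla\chi_g$. Then
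\begin{equation}\label{e:ce}
\tilde\sigma_g(\Psi_c(\delta))=\sigma_g(\delta)\qquad\text{on }O_1 .
\end{equation}
As $c\to0$, every derivative of $\chi_g$ tends to zero uniformly. In particular, the Jacobian of $\tilde\sigma_g$ is everywhere positive definite for small $c$.

Let $\phi_g$ be the density of $-\varepsilon$ in group $g$. It is continuous and positive, and $\sigma_g=(\nabla w)*\phi_g$. Consider the operator $L=(-1)^{J+1}\partial_1\cdots\partial_J(\partial_1+\dots+\partial_J)$. Since $\sum_j\partial_jw=1-\mathbf 1\{u\leq0\}$, the distribution $Lw$ is the unit mass at zero. Therefore
\[
\tilde\sigma_g=(\nabla w)*(\phi_g+L\chi_g).
\]
The function $L\chi_g$ integrates to zero, is supported in $O_3$, and tends to zero uniformly. So $\phi_g+L\chi_g$ is a probability density for small $c\neq0$.

Let this be the density of $-\tilde\varepsilon$ in group $g$, and set $\tilde\beta=\beta$ and $\tilde\xi=\Psi_c(\xi+X\beta)-X\beta$. This structure satisfies Assumption~\ref{a:reg}. By \eqref{e:ce}, it is observationally equivalent to the true one. A shift as in part (i) makes it satisfy Assumption~\ref{a:iv} as well. The Jacobian of $\tilde\xi$ with respect to $\xi$ is $I+cDv$. The matrix $Dv$ has rank one, because $v$ depends on $\delta$ only through $t$, and $dv_j/dt\neq0$ for $j\geq1$. For $J\geq2$, $I+cDv$ is thus not a multiple of the identity, and the conclusion of Proposition~\ref{p:main} fails.\qed

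\end{document}
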